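\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\BB}{\mathrm{BB}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\STr}{STr}
\DeclareMathOperator{\SDet}{SDet}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Tr}{Tr}
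\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Efetov's sigma model in three dimensions]
{Spontaneous symmetry breaking and diffusion in Efetov's
supersymmetric sigma model in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The standard field theory of disordered electrons without
time-reversal symmetry is Efetov's non-linear sigma model with target
$\mathrm U(1,1|2)/\mathrm U(1|1)\times\mathrm U(1|1)$. We study the
full model on $\Z^d$, $d\ge3$, at large fixed coupling and prove that
its non-compact symmetry is spontaneously broken. We also prove that
in the thermodynamic limit the two-point function has the diffusive
form of a Goldstone mode, up to an error which stays small as the
symmetry-breaking field is removed.
\end{abstract}
\maketitle

\section{Introduction}

Much of the physical theory of disordered metals rests on Efetov's
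supersymmetric sigma model \cite{efetov}, which grew out of the
hyperbolic models of Wegner and Sch\"afer \cite{wegner,sw}. In the
unitary class the field lives on a superspace with underlying manifold
$\mathrm H^2\times\mathrm S^2$. The basic prediction is that in
dimension $d\ge3$ and at large coupling the symmetry
$\mathrm{SU}(1,1)$ of $\mathrm H^2$ is broken. The broken phase is the
metal, and its Goldstone mode describes diffusion.

Spencer and Zirnbauer \cite{SZ} proved symmetry breaking for the
Boson-Boson sector $\mathrm H^2$ taken alone. They named as the main
open problem the treatment of the Boson-Fermion sector, which ties
$\mathrm H^2$ to $\mathrm S^2$. A phase transition was later proved for
the simplified target $\mathrm H^{2|2}$ \cite{DSZ,DS}, where the
Grassmann integral leaves a positive measure. No such positivity is
known for Efetov's model. M.~and T.~Shcherbina \cite{SS} derived a
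sigma model of Efetov's type from block band matrices and analysed it
for $d=1$, with a coupling that grows with the volume. The results of
\cite{DYYY} on band matrices in $d\ge3$ likewise need a band width that
grows with the volume. Here we treat Efetov's model itself, at fixed
coupling and in arbitrary volume.

We follow the conventions of \cite{circular}. Let $Z,\tZ$ be
$2\times2$ supermatrices with $\tZ_\BB=\overline{Z_\BB}$, $|Z_\BB|<1$
and $\tZ_{\rm FF}=-\overline{Z_{\rm FF}}$. They are coordinates for
\[
 Q=\begin{pmatrix}Q^{++}&Q^{+-}\\Q^{-+}&Q^{--}\end{pmatrix}
 =\begin{pmatrix}1&Z\\ \tZ&1\end{pmatrix}\Sigma
  \begin{pmatrix}1&Z\\ \tZ&1\end{pmatrix}^{-1},\qquad
 \Sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
Let $DQ$ be the invariant Berezin measure. For a cube
$\Lambda\subset\Z^d$ put $Q_x=\Sigma$ outside $\Lambda$, and define
\begin{equation}\label{action}
 A_\Lambda=\frac\beta4\sum\nolimits'\STr(Q_xQ_y)
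 +\frac h4\sum_{x\in\Lambda}\STr(\Sigma Q_x),\qquad
 \langle\,\cdot\,\rangle_\Lambda=\int(\,\cdot\,)\,\e^{-A_\Lambda}
 \prod_{x\in\Lambda}DQ_x .
\end{equation}
The first sum runs over the nearest-neighbor edges which meet
$\Lambda$. With the usual normalization of $DQ$ one has
$\langle1\rangle_\Lambda=1$.

Let $g_t\in\mathrm{SU}(1,1)$ act as
$\left(\begin{smallmatrix}\cosh t&\sinh t\\ \sinh t&\cosh t
\end{smallmatrix}\right)$ on the bosonic components and trivially on
the fermionic ones. Consider the observable $F$ and its translates,
\[
 F(Q)=\SDet(1-\tZ Z),\qquad F_t(Q)=F(g_tQg_t^{-1}).
\]
Note that $F_t(\Sigma)=\cosh^{-2}t$. The two-point function and its
Fourier transform are
\begin{gather*}
 \cG_\Lambda(x,y)=-\tfrac14\big\langle(Q_x^{-+})_\BB\,
 (Q_y^{+-})_\BB\big\rangle_\Lambda,\\
 \widehat\cG_\Lambda(\xi)=|\Lambda|^{-1}\sum\nolimits_{x,y\in\Lambda}
 \cG_\Lambda(x,y)\cos\xi\cdot(x-y).
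\end{gather*}
Our results are the following.

\begin{thm}\label{thm1}
For $d\ge3$ there are $\beta_0,c>0$ such that
\[
 0\le\langle F_t(Q_x)\rangle_\Lambda-\cosh^{-2}t\le\beta^{-c}
\]
for all $\beta\ge\beta_0$, $h\ge0$, $t\in\mathbb R$, all cubes
$\Lambda$ and all $x\in\Lambda$.
\end{thm}

\begin{thm}\label{thm2}
Let $d\ge3$, $\beta\ge\beta_0$ and $\omega(\xi)=\sum_i(2-2\cos\xi_i)$.
For all $0<h\le1$ and all $\xi\in[-\pi,\pi]^d$,
\[
 \limsup_{|\Lambda|\to\infty}\Big|\,h\,\widehat\cG_\Lambda(\xi)
 -\frac h{h+\beta\omega(\xi)}\Big|\le\beta^{-c}.
\]
\end{thm}

\begin{rem}
In an $\mathrm{SU}(1,1)$-invariant state $\langle F_t\rangle$ would be
independent of $t$, hence equal to $1$. Theorem \ref{thm1} excludes
this in the limit $\Lambda\to\Z^d$, $h\to0$, taken in either order.

In Theorem \ref{thm2}, $h\,\cG_\Lambda(x,\cdot)$ plays the role of the
distribution of an electron at an exponential time of mean $1/h$. At
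$\xi=\kappa\sqrt{h/\beta}$ and $h\to0$, localization would give the
value $1$. The theorem gives instead the value $(1+\kappa^2)^{-1}$ of
Brownian motion, within $\beta^{-c}$, at arbitrarily long times.
\end{rem}

The proof begins by reading Zirnbauer's color-flavor transformation
backwards. This exhibits \eqref{action} as the limit of a network of
Haar-distributed scatterers joined by many weak channels. We attach
extra leads to the network and close them again with random phases.
On average, closing a lead acts on the transmission probabilities
exactly as Gaussian elimination acts on a Markov chain. The
fluctuations form a matrix martingale whose size decreases with the
length scale when $d\ge3$. Where a fluctuation is too large we
substitute harmless values for the random variables. The true values
are restored at a later scale, where the change has low rank.

The closest earlier work is the recent preprint \cite{OAI} on
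absolutely continuous spectrum for the Anderson model. The general plan
of our induction appears there first. This includes revealing the
disorder in random order, controlling a Laplacian of squared
amplitudes together with fourth moments of rows, substituting
variables after a failure, removing the substitutes later by means of
unitarity, and counting separated failures. No result of \cite{OAI} is
used. The points specific to the present problem are the limit of
infinitely many channels per site, the non-symmetric Laplacian of the
unitary class, and the comparison with constant $1+o(1)$ needed for
Theorem \ref{thm2}. The use of a matrix martingale to control Gaussian
elimination in random order is due to Kyng and Sachdeva \cite{KS}, and
multiscale analysis goes back to Fr\"ohlich and Spencer \cite{FS}.

Section \ref{s:net} relates the sigma model to the network, and
Sect.\ \ref{s:states} sets up the induction. Sections \ref{s:phases}
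and \ref{s:range} contain the local estimates. They are assembled in
Sect.\ \ref{s:dec}, and the true variables are restored in Sect.\
\ref{s:heal}. The theorems are deduced in Sect.\ \ref{s:reg}. The
Appendix provides the start of the induction.

Several questions remain open. Our order parameter is bounded, and we
do not prove uniform bounds on moments of $Q_x$, which would be the
literal counterpart of the theorem in \cite{SZ}. The error in Theorem
\ref{thm2} should vanish as $h\to0$ if $\beta$ is replaced by a
renormalized diffusion constant. We do not prove this, nor pointwise
decay of $\cG$ like $|x-y|^{2-d}$.

\section{The model as a scattering network}\label{s:net}

\subsection{Closing ports}

Let $S$ be a unitary matrix taking incoming to outgoing amplitudes. Its
indices are called \emph{ports}. Feeding the outgoing amplitudes back
through a contraction $W$ gives $G(W)=S(1-WS)^{-1}$. With $G=G(W)$,
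\begin{equation}\label{res}
 G(W+\Delta)=G+GXG,\qquad
 X=(1-\Delta G)^{-1}\Delta=\Delta+\Delta\,G(W+\Delta)\,\Delta .
\end{equation}
If $W$ is unitary on some ports and zero on the others, we call the
former \emph{closed} and the latter \emph{open}. The restriction of $G$
to the open ports is again unitary. Reopening ports preserves the
invertibility of $1-WS$, since a solution of $\psi=WS\psi$ has no
outgoing amplitude on the open ports.

Put $T_{xy}=|S_{xy}|^2$. This matrix is doubly stochastic. Closing one
port $a$ with a phase $w$ gives
\[
 S'_{xy}=S_{xy}+\zeta S_{xa}S_{ay},\qquad \zeta=w/(1-wS_{aa}).
\]
For uniform $w$ we have $\E\zeta=0$ and $\E|\zeta|^2=(1-T_{aa})^{-1}$.
Hence, for $x,y\ne a$,
\begin{align}
 T'_{xy}&=T_{xy}+\frac{T_{xa}T_{ay}}{1-T_{aa}}+\Xi_a(x,y),
 \label{step}\\
 \Xi_a(x,y)&=2\re\big(\zeta\overline{S_{xy}}S_{xa}S_{ay}\big)
 +\big(|\zeta|^2-\E|\zeta|^2\big)T_{xa}T_{ay}.\notag
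\end{align}
The matrix $\Xi_a$ has mean zero, and its row and column sums vanish.
Suppose $T_{aa}\le1/2$. Since $\|\overline S\|=1$, we have for real
$f,g$ and all constants $c,c'$
\begin{equation}\label{bil}
 |(f,\Xi_ag)|^2\le C\sum_{x\ne a}T_{xa}(f_x-c)^2
 \sum_{y\ne a}T_{ay}(g_y-c')^2 .
\end{equation}
The first two terms of \eqref{step} describe a Schur complement of
$1-T$, and $\Xi_a$ lives on the ports which remain open. So after
closing $a_1,\dots,a_t$,
\begin{equation}\label{schur}
 1-T^t=\text{Schur complement of }\,1-T-\Theta^t,\qquad
 \Theta^t=\Xi_{a_1}+\dots+\Xi_{a_t}.
\end{equation}

\begin{lem}\label{wegner}
Let $S$ be a contraction and $U$ a random unitary matrix whose law is
invariant under multiplication by phases. For unit vectors
$\varphi,\psi$,
\[
 \PP\big\{|(\varphi,(U^{-1}-S)^{-1}\psi)|>u\big\}\le C/u .
\]
\end{lem}

\begin{proof}
Replace $U$ by $zU$ and condition on $U$. The matrix $(1-zUS)^{-1}$ is
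analytic with positive real part for $|z|<1$, and equals $1$ at $z=0$.
Apply polarization to the vectors $\varphi,U\psi$ and use Kolmogorov's
weak $L^1$ bound.
\end{proof}

\subsection{The network}

Fix $M>\max(\beta,h)$ and put $\tau=\beta/M$. Each $x\in\Lambda$ has a
finite set of channels, on which an independent Haar unitary $U_x$
acts. Let $U=\bigoplus U_x$. The channels are fed back through a matrix
$R$. Each edge within $\Lambda$ carries $M$ pairs of channels, one
channel at each end, and on each pair
\[
 R=\begin{pmatrix}\sqrt{1-\tau}&\ii\sqrt\tau\\
 \ii\sqrt\tau&\sqrt{1-\tau}\end{pmatrix}.
\]
A \emph{lead} of transmission $t_a$ is a channel $a$ joined to the
outside by the same barrier, with $t_a$ in place of $\tau$. Thus
$R_{aa}=\sqrt{1-t_a}$. The lead is \emph{ideal} if $t_a=1$. Each edge
leaving $\Lambda$ carries $M$ \emph{boundary leads} of transmission
$\tau$. If $h>0$, each site has $M$ \emph{field leads} of transmission
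$h/M$. The unitary scattering matrix between the leads is
\begin{equation}\label{smat}
 S_{ab}=\sqrt{1-t_a}\,\delta_{ab}-\sqrt{t_at_b}\,G_{ab},\qquad
 G=U(1-RU)^{-1}.
\end{equation}

Closing some channels of a Haar unitary by an independent unitary
matrix leaves a Haar unitary, because the result has an invariant law.
So we may add leads and close them again without changing the law of
the network.

Given $\xi$, let $f_a=\e^{\ii\xi\cdot x}$ for a lead $a$ at $x$, except
that $f=0$ on the boundary leads. Define
\[
 \cE=\tfrac12\sum\nolimits_{a,b}T_{ab}|f_a-f_b|^2=\re\,(f,(1-T)f).
\]

\begin{lem}\label{cf}
For the network just described,
\begin{equation}\label{cf2}
 \lim_{M\to\infty}\E\,\cE=h|\Lambda|\big(1-h\,
 \widehat\cG_\Lambda(\xi)\big).
\end{equation}
If an ideal lead $o$ is added at $x$, then
\begin{equation}\label{cf1}
 \langle F_t(Q_x)\rangle_\Lambda=\lim_{M\to\infty}
 \E\,\big(1+(1-T_{oo})\sinh^2t\big)^{-1}.
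\end{equation}
\end{lem}

\begin{proof}
The color-flavor transformation \cite[Eq.\ (3)]{circular} states that
\[
 \int_{\mathrm U(K)}\!\!dU\,
 \e^{\bar\psi_+U\psi_++\bar\psi_-U^*\psi_-}
 =\int DQ\,\SDet^K(1-\tZ Z)\,
 \e^{\bar\psi_+Z\psi_-+\bar\psi_-\tZ\psi_+}
\]
for supervectors $\psi_\pm\in\mathbb C^K\otimes\mathbb C^{1|1}$. We
need it only for large $K$; see \cite{revisited} for its range of
validity. Apply it at every site and do the Gaussian integral over
$\psi$. Let $\mathbf R$ equal $R+J$ on the bosonic and $R$ on the
fermionic components. Then
\begin{equation}\label{gen}
 \E\,\big|\Det(1-JG)\big|^{-2}=\int\prod_xDQ_x\,
 \frac{\SDet(1-\tZ Z)}{\SDet(1-\tZ\mathbf RZ\mathbf R^*)},
\end{equation}
where $Z$ acts as $Z_x$ on every channel at $x$. (One first replaces
$R$ by $\rho R$ and lets $\rho\uparrow1$. The bosonic denominator of a
pair of channels is
$(1-\rho^2|z|^2)(1-\rho^2|z'|^2)+\tau\rho^2|z-z'|^2$, with $z,z'$ the
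two values of $Z_\BB$, so the convergence is dominated.)

At $J=0$ the integrand factorizes. A lead at $x$ gives
$\SDet^{-1}(1+t_aY_x)$, where $Y=(Q^{++}-1)/2$ and
$\STr Y=\frac14\STr\Sigma Q$. A pair of channels gives the inverse
superdeterminant of $PR^*P$ on the range of the projection
$P=\frac12(1+Q_x\oplus Q_y)$. This is invariant under simultaneous
conjugation of $Q_x,Q_y$, and it equals $\SDet^{-1}(1+\tau Y_x)$ when
$Q_y=\Sigma$. Therefore the integrand tends to $\e^{-A_\Lambda}$ with
all its derivatives. The numerical part of $Y_{\rm FF}$ lies in
$[-1,0]$. So each edge supplies, up to a polynomial, a factor
$(1+\tau Y_\BB)^{-M}$, which decreases with $M$. Since every site is
connected to the boundary, dominated convergence applies.

Take $J=j\,e_oe_o^*$ with $j=\tanh t$. The phase of $G_{oo}$ is
uniform, so the left side of \eqref{gen} is $\E(1-j^2T_{oo})^{-1}$. On
the right the lead $o$ gives $F/(1-j^2\tZ_\BB Z_\BB)$. Also
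\[
 F_t=F\,(\cosh t+Z_\BB\sinh t)^{-1}(\cosh t+\tZ_\BB\sinh t)^{-1}.
\]
Averaging this over the symmetry
$(Z,\tZ)\mapsto(\e^{\ii\phi}Z,\e^{-\ii\phi}\tZ)$ proves \eqref{cf1}.

Now take $J=j\,e_ae_b^*$ for distinct field leads at $x$ and $y$, and
apply $\partial_j\partial_{\bar j}$ at $0$. As $M\to\infty$ we get
\[
 \E|G_{ba}|^2\to\big\langle[\tZ_x(1-Z_x\tZ_x)^{-1}]_\BB\,
 [Z_y(1-\tZ_yZ_y)^{-1}]_\BB\big\rangle_\Lambda=\cG_\Lambda(x,y).
\]
The choice $a=b$ shows that $\E|G_{aa}|^2$ stays bounded. Averaging over
the phase of $U$ gives $\E G_{aa}=0$. Thus
$1-\E T_{aa}=h/M+O(M^{-2})$ by \eqref{smat}, and \eqref{cf2} follows.
\end{proof}

\section{Regular states and defects}\label{s:states}

Until Sect.\ \ref{s:reg} there are no field leads, $\Lambda$ is fixed
and $M$ is large. Distances are measured in the maximum norm, and a
port has the position of its site.

\subsection{The variables}

Attach $K_0=M^2$ ideal leads to every site. These are now the ports.
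The boundary leads are never closed, and we collect them in one index
$\partial$. Thus $|a-\partial|=\dist(a,\Lambda^c)$, entries of $T$ are
summed over $\partial$, and $|G_{a\partial}|$, $|G_{\partial a}|$ are
Euclidean norms. Functions on ports are extended by zero at $\partial$.

Put $\alpha=10^{-4}$ and $K_{i+1}=K_i-\lfloor K_i^{1-\alpha}\rfloor$.
Let $n$ be the first $K_i$ below $2\beta^{1.001}$. At each site, and for
each $K_i\ge n$, rotate the incoming and the outgoing amplitudes of the
$K_i$ open ports by two Haar unitaries. If $K_i>n$, then close
$K_i-K_{i+1}$ of the ports with phase $1$. Each of the last $n$ ports
has a uniform phase with which it can be closed. These independent
rotations and phases are the \emph{true variables}. If we insert all of
them but leave an independent set $\cX$ of ports open, we obtain the law
of the network with ideal leads $\cX$.

We generate the variables by \emph{trials}. Suppose that some of them
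have conditional law $\mu$ given the past, and that a set $\Omega$ of
acceptable values has $\mu(\Omega)\ge1-\pi$. Write
\[
 \mu=(1-\pi)\,\mu(\,\cdot\,|\,\Omega)+\pi\nu,\qquad 0\le\nu\le\mu/\pi,
\]
and toss an independent coin which fails with probability exactly
$\pi$. On success, draw the variables from $\mu(\,\cdot\,|\,\Omega)$ and
use them. On failure they are \emph{suspended}: they have law $\nu$ and
stay hidden, and we use a point of $\Omega$ in their place. Variables not
yet involved are \emph{fresh} and keep their product law. Outside
Sect.\ \ref{s:heal}, a trial which calls for a suspended variable uses
an independent copy with the original law. The values actually used
define the \emph{state}.

The true variables suspended by one failure form a \emph{defect}.
Given the past, different defects are independent. A defect has a
support (a set of sites), a center in its support, and a
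\emph{weight}. The weight bounds the diameter of the support, the
logarithm of the density relative to the original law, and three times
the number of ports on which the variables act. Rotations of size $K$
are tried one site at a time with $\pi=K^{-p}$. A failure gives a defect
of weight $3K$ supported at that site. The constant $p=p(d)$ is fixed in
Lemma \ref{count}, and $\beta_0$ is chosen after it.

Let $K(x)$ be the largest size of a rotation suspended at $x$, or $n$
if there is none. All states are obtained by closing ports of the
scattering matrix which has $K(x)$ open ports at each $x$. From now on
$G$ denotes the corresponding matrix $G(W)$, in the bases given by the
rotations used. Put $v_a=0$ for the last $n$ ports of each site and for
$\partial$, and $v_a=3K(x)$ for the other ports at $x$. We write $\cA$
for the set of open ports, $S$ for the restriction of $G$ to
$\cA\cup\partial$, and $L$ for the restriction of $1-T$ to $\cA$.

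\subsection{The induction hypothesis}

Fix $\theta\in[\frac1{400},\frac1{100}]$ and $\eta=10^{-9}/d$. Starting
from $\delta_0=\beta^{-1/5}$, $\ell_0=2$ and
$\varepsilon_0=\beta^{-\alpha/10}$, define
\begin{gather*}
 q_k=\delta_k^\theta,\qquad \lambda_k=\delta_k^{-\eta},\qquad
 N_k=\delta_k^{-30d},\\
 \delta_{k+1}=q_k^{1/30}\delta_k,\qquad
 \ell_{k+1}=\lambda_k^{12}q_k^{-1/2}\ell_k,\qquad
 \varepsilon_{k+1}=\varepsilon_k+2\delta_k^{1/4}.
\end{gather*}
Step $k$ keeps a fraction of about $q_k$ of the open ports. We have
$\varepsilon_k\le\varepsilon:=2\varepsilon_0$ and
$\ell_k\le\delta_k^{-16}$. The number of ports in any local problem of
step $k$ will be less than $N_k/3$. The trials of step $k$ have
$\pi=\delta_k^p$, and their defects have weight $N_k$.

We usually drop the index from $\delta,q,\lambda,N,\ell$. A quantity is
\emph{negligible} if it is at most $\e^{-c\lambda^2}$. An event is
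\emph{likely} if, for every fixed $r$, its probability is at least
$1-\delta^r$ once $\beta$ is large. Constants depend only on $d$ and
$p$, and all estimates are uniform in $k,\theta,\Lambda,M$.

Let $\Gamma$ be the Green's function of $-\beta\Delta$ in $\Lambda$ with
Dirichlet conditions, regarded as a matrix on $\cA$. Both $\Gamma$ and
its counterpart on $\Z^d$ are bounded by
$\gamma(x)=C\beta^{-1}(1+|x|)^{2-d}$. The classical counterpart of $L$
is $\cL=(1+\Gamma)^{-1}$, whose quadratic form is
\begin{equation}\label{ref}
 \|f\|_\cL^2=\min_u\Big\{\sum\nolimits_{a\in\cA}|f_a-u(a)|^2
 +\beta\|\nabla u\|^2\Big\}.
\end{equation}
Here $u$ is a function on sites which vanishes outside $\Lambda$. The
Schur complement of $\cL$ on a subset of $\cA$ is the matrix $\cL$ of
that subset. We say that $L$ is \emph{$\varepsilon$-close} to $\cL$ if
$|(f,(L-\cL)g)|\le\varepsilon\|f\|_\cL\|g\|_\cL$ for all $f,g$.

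A state is \emph{regular at level $k$} if $L$ is $\varepsilon_k$-close
to $\cL$ and
\begin{gather}
 \sum\nolimits_{b\in\cA\setminus a}(T_{ab}^2+T_{ba}^2)\le\delta^2,\qquad
 \sum\nolimits_{b\in\cA\setminus a}\gamma(a-b)^4\le\delta^{12}
 \qquad(a\in\cA),\label{R2}\\
 \sum\nolimits_{b\in\cA,\,|b-x|\le\ell}\gamma(x-b)\le\delta^{-1/100}
 \qquad(x\in\Z^d),\label{R3}\\
 |G_{ab}|\le\exp\big(\lambda+v_a+v_b-|a-b|/\ell\big)
 \qquad\big((a,b)\ne(\partial,\partial)\big).\label{R4}
\end{gather}
By \eqref{R3}, a ball of radius $\ell$ holds at most
$C\beta\ell^{d-2}\delta^{-1/100}$ open ports. Summing over such balls
gives
\begin{equation}\label{dens}
 \sum\nolimits_{b\in\cA,\,|b-x|\le\rho}\gamma(x-b)\le
 C(\rho/\ell)^2\delta^{-1/100}\qquad(\rho\ge\ell).
\end{equation}

\begin{thm}\label{ind}
Let $\beta\ge\beta_0$. Outside an event whose probability tends to zero
as $M\to\infty$, the construction below produces a regular state at
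every level $k\ge0$, whatever the outcome of the coins.
\end{thm}

Level $0$ is treated in the Appendix. Step $k$, which leads from level
$k$ to level $k+1$, occupies Sects.\ \ref{s:phases}--\ref{s:heal}.

\subsection{Three auxiliary lemmas}

For a cube $B$, let $jB$ be the concentric cube with $j$ times its side.

\begin{lem}\label{seq}
Let independent variables be distributed among the cubes of a tiling.
Suppose that to each cube $B$ belongs a likely event which depends only
on the variables in $7B$. Then one trial per cube, with $\pi=\delta^p$,
produces values for which all the events hold.
\end{lem}

\begin{proof}
Treat the cubes in turn. For each event, follow its conditional
probability of failure given the values used so far. Accept the values
in a cube if none of the $7^d$ probabilities concerned grows by more
than a factor $7^d\delta^{-p}$. By Markov's inequality the acceptable
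set has measure at least $1-\delta^p$. Each probability is changed at
most $7^d$ times. So it ends below $1$, and hence at $0$.
\end{proof}

\begin{lem}\label{close}
For $\varepsilon<1$, being $\varepsilon$-close is preserved by taking
Schur complements.
\end{lem}

\begin{proof}
Completing a square shows that $\|y-x\|\le\varepsilon\|x\|$ is
equivalent to $\|(1-\varepsilon^2)x-y\|\le\varepsilon\|y\|$. Hence $L$
is $\varepsilon$-close to $\cL$ if and only if
$(1-\varepsilon^2)L^{-1}$ is $\varepsilon$-close to $\cL^{-1}$. The
inverse of a Schur complement is a restriction of the inverse.
\end{proof}

\begin{lem}\label{sum}
Assume \eqref{R3}, and tile $\Z^d$ by cubes $B$ of side $b$, where
$\ell\le b\le\lambda^{15}q^{-1/2}\ell$. Let $\Theta_B$ be real matrices
on $\cA\cup\partial$ with zero row and column sums. Suppose that the
restriction of $\Theta_B$ to $\cA\cap5B$ has norm at most
$\delta^{0.3}$, and that
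\[
 |\Theta_B(x,y)|\le\e^{-\lambda-(\dist(x,B)+\dist(y,B))/b}
\]
if $x$ or $y$ is at distance more than $2b$ from $B$. Then
$|(f,\sum_B\Theta_Bg)|\le\delta^{1/4}\|f\|_\cL\|g\|_\cL$.
\end{lem}

\begin{proof}
Let $u$ be the minimizer in \eqref{ref}, and let $e(y)$ be the part of
the minimum located at the site $y$. Put
$e_B(f)=\sum_y\e^{-\dist(y,B)/2b}e(y)$, so that
$\sum_Be_B(f)\le C\|f\|_\cL^2$.

Let $c_B$ be the mean of $u$ on $7B$ if $5B\subset\Lambda$, and $0$
otherwise. In the second case $u$ vanishes on a fixed fraction of $7B$.
Multiply $u-c_B$ by a cutoff which is $1$ on $5B$ and $0$ outside $7B$.
In both cases Poincar\'e's inequality shows that the product $\tilde u$
has $\beta\|\nabla\tilde u\|^2\le Ce_B(f)$. The sum of $\tilde u^2$ over
$\cA\cap5B$ is at most $\beta\|\nabla\tilde u\|^2$ times the norm of the
Green's function on this set. So \eqref{dens} gives
\[
 \sum\nolimits_{a\in\cA\cap5B}(f_a-c_B)^2\le\delta^{-0.03}e_B(f).
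\]
Summation along paths gives
$|f_x-c_B|\le Cb^C\e^{\dist(x,B)/3b}e_B(f)^{1/2}$ for all $x$, including
$\partial$. Moreover $f_\partial-c_B=0$ if $\dist(\partial,B)\le2b$. We
may subtract constants from $f$ and $g$, and so
$|(f,\Theta_Bg)|\le C\delta^{0.27}e_B(f)^{1/2}e_B(g)^{1/2}$. Now sum
over $B$.
\end{proof}

\section{Integration of the phases}\label{s:phases}

We use Freedman's inequality in the following form \cite{tropp}. Let a
martingale of $D\times D$ matrices start at $0$ and have increments of
norm at most $J$. If both predictable quadratic variations have norm at
most $V$, then the norm of the martingale ever exceeds $u$ with
probability at most $2D\exp(-u^2/(2V+Ju))$.

Let the state be regular and let $\cQ\subset\cA$, $|\cQ|\le N$. Close a
subset of $\cQ$ in uniformly random order, with uniform phases. Then do
the same with a second subset, which may be empty. Let $T^t,\Theta^t$ be
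as in \eqref{schur}, and let $\Theta_B^t$ be the part of $\Theta^t$ which
comes from ports in a given set $B$.

\begin{lem}\label{mart}
Fix $B$ and a function $\phi:\cQ\to[0,2]$. It is likely that for all
$t$, all $f,g$ supported in $\cQ$ and all open $x\in\cQ$,
\begin{gather}
 |(f,\Theta^tg)|,\ |(f,\Theta_B^tg)|\le\delta^{1/3}\|f\|_\cL\|g\|_\cL,
 \label{m1}\\
 |(\Theta^t\phi)_x|\le\delta^{1/3},\qquad T^t_{xx}\le4\varepsilon,
 \label{m2}\\
 \sum\nolimits_{y\in\cQ\setminus x}(T^t_{xy})^2\le\lambda^2\delta^2,
 \qquad
 \sum\nolimits_{y\in\cQ\setminus x}(T^t_{yx})^2\le\lambda^2\delta^2.
 \label{m3}
\end{gather}
Suppose also that $\cR\subset\cQ$ stays open, and that initially
\begin{equation}\label{thin}
 \sum\nolimits_{b\in\cR\setminus a}(T_{ab}+T_{ba})\le4q
\end{equation}
for all $a\in\cQ$. Then it is likely that, for all $x\in\cR$, the sums
\eqref{m3} restricted to $y\in\cR$ increase by at most
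$\lambda^3q^{1/4}\delta^2$.
\end{lem}

\begin{proof}
Stop at the first violation of \eqref{m1} or \eqref{m3}. All estimates
below concern a step which starts before this time. If $i$ ports of the
current subset remain, the next one is uniform among them. So a
conditional expectation is bounded by $1/i$ times a sum over
$a\in\cQ$, and these factors $1/i$ add up to at most $C\log N$.

Restrict $L$ and $\cL$ to $\cQ$, and let $\cL^t$ be the Schur complement
of the latter on the ports still open. By \eqref{schur} and Lemma
\ref{close}, $L^t$ is $2\varepsilon$-close to $\cL^t$. Also
$1\le(\cL^t)^{-1}\le1+\Gamma$. By \eqref{R2} the off-diagonal entries of
$\Gamma$ are at most $\delta^3$. Hence
\begin{equation}\label{nash}
\begin{split}
 (\psi,(\cL^t)^{-1}\psi)&\le(1+\varepsilon)\|\psi\|_2^2
 +\delta^3\|\psi\|_1^2,\\
 (\psi,T^t\psi)&\le3\varepsilon\|\psi\|_2^2+\delta^3\|\psi\|_1^2,
\end{split}
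\end{equation}
where the second line uses $1-\cL^t\le(\cL^t)^{-1}-1$. In particular
$T^t_{xx}\le4\varepsilon$.

Apply the first line to $\psi_y=(T^t_{ay})^{1/2}\varphi_y$, $y\ne a$,
and use duality. This gives
\[
 \sum\nolimits_{y\ne a}T^t_{ay}g_y^2\le3\lambda\delta\|g\|_\cL^2,
\]
and the same for columns. By \eqref{bil} with $c=c'=0$, the increments
$\cL^{-1/2}\Xi_a\cL^{-1/2}$ have norm at most $C\lambda\delta$. For the
quadratic variation use \eqref{bil} with $c=f_a$, $c'=0$, together with
\[
 \sum\nolimits_{a,x}T^t_{xa}(f_x-f_a)^2\le2(f,L^tf)\le4\|f\|_\cL^2 .
\]
The other quadratic variation is symmetric. Thus
$V\le C\lambda\delta\log N$, and Freedman's inequality gives
\eqref{m1}. Similarly, dropping the index $t$,
\[
 |(\Xi_a\phi)_x|^2\le CT_{xa}\big(|(S\phi S^*)_{ax}|^2+T_{xa}\big).
\]
The sum over $a\in\cQ\setminus x$ is at most $C\lambda\delta$, since
$\|S\phi S^*\|\le2$. This gives \eqref{m2}.

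For \eqref{m3} let $r=(T^t_{xy})_{y\in\cQ\setminus x}$ and
$\kappa_a=r_a\sum_{y\ne a}T^t_{ay}r_y$. Expanding the square, we find
that closing $a\ne x$ increases $\|r\|_2^2$ by at most
\begin{equation}\label{incr}
 m+C\kappa_a+C\lambda^2\delta^2r_a^2,\qquad
 m=4\re\Big(\zeta S_{xa}\sum\nolimits_{y\ne a}
 r_y\overline{S_{xy}}S_{ay}\Big).
\end{equation}
Here $m$ has mean zero and $m^2\le C\|r\|_2^2\kappa_a$. Put
$Y=\|r\|_2^2+\delta^2$. Then $\kappa_a\le\lambda\delta Y$, and
$\sum_a\kappa_a\le C\varepsilon Y$ by \eqref{nash}. So the increment of
$\log Y$ is bounded by a variable of size $C(\lambda\delta)^{1/2}$ whose
conditional first and second moments are at most $C\varepsilon/i$. By
Freedman's inequality, $\log Y$ grows by more than $\log\lambda$ with
probability at most
\[
 2\exp\big(-c(\log\lambda)^2/(\varepsilon\log N)\big)
 =2\delta^{c'/\varepsilon}.
\]
Since $\varepsilon\to0$ as $\beta\to\infty$, this proves \eqref{m3} for
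rows. Columns are alike.

For the last claim split $r=r'+r''$, with $r'$ supported on $\cR$ and
$r''$ off $\cR$. The bound \eqref{incr} holds for $\|r'\|_2^2$ with $y$
restricted to $\cR$, and now $\sum_a\kappa_a\le(r'',T^tr')$. Entrywise
$T^t\le(L^t)^{-1}$, and $(L^t)^{-1}$ is a restriction of
$(L-\Theta^t)^{-1}$. So by \eqref{m1} and \eqref{nash},
\[
 (r'',T^tr')\le(r'',L^{-1}r')+C\delta^{1/3}\lambda^2\delta^2 .
\]
Write $L=D-T^\circ$, with $D$ its diagonal. Then
$L^{-1}=D^{-1}+L^{-1}T^\circ D^{-1}$, and the first term does not
contribute. By \eqref{thin} and Schur's test, $T^\circ D^{-1}r'$ has
$\ell^2$ norm at most $C\sqrt q\,\lambda\delta$. Its $\ell^1$ norm is at
most $2$. Using \eqref{nash} again we get
$\sum_a\kappa_a\le C\sqrt q\,\lambda^2\delta^2$. The total drift is thus
at most $C\sqrt q\,\lambda^2\delta^2\log N$. Freedman's inequality, with
$V=C\sqrt q\,\lambda^4\delta^4\log N$ and $J=C(\lambda\delta)^{5/2}$,
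completes the proof.
\end{proof}

\section{Bounds on the range}\label{s:range}

Put $\ell'=\lambda^6q^{-1/2}\ell$. We show that a wave which meets an
open port after about $1/q$ scatterings travels no farther than
$\ell'$.

\begin{lem}\label{range}
Let the state be regular. Let $\cC\subset\cA$, $|\cC|\le N$, satisfy
\begin{equation}\label{gap}
 \sum\nolimits_{b\in\cC}T_{ab}\le1-q/4,\qquad
 \sum\nolimits_{b\in\cC}T_{ba}\le1-q/4\qquad(a\in\cC).
\end{equation}
Let $W$ be a diagonal matrix of uniform phases and
$X=(W^{-1}-S_{\cC\cC})^{-1}$. It is likely that $\|X\|\le\e^\lambda$ and
that all $X_{ab}$ with $|a-b|>\ell'$ are negligible.
\end{lem}

\begin{proof}
The norm bound follows from Lemma \ref{wegner}. For the decay we first
treat the Markov chain $T$. Let $L_s$ and $L_a$ be the symmetric and
antisymmetric parts of $L_{\cC\cC}$. Then $L_s\ge q/4$ by \eqref{gap},
and $\|L_s^{-1/2}L_aL_s^{-1/2}\|\le1/2$ because $L$ is close to $\cL$.
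Let $\chi$ have Lipschitz constant $\sqrt q/(\lambda^2\ell)$. By
\eqref{R4}, jumps longer than $3\lambda\ell$ have total weight at most
$\e^{-\lambda}$, even with the factor $\e^{|\chi_a-\chi_b|}$. Therefore
\[
 \sum\nolimits_b(T_{ab}+T_{ba})\big(\cosh(\chi_a-\chi_b)-1\big)
 \le Cq/\lambda^2 .
\]
It follows that $\|\e^\chi L_s^{-1}\e^{-\chi}\|\le8/q$ and
$\|\e^\chi L_a\e^{-\chi}\|\le2$. Truncate the series
$\sum_j(-L_s^{-1}L_a)^jL_s^{-1}$ after $\sqrt\lambda$ terms. With
$\rho=\lambda^3q^{-1/2}\ell$ we obtain
\begin{equation}\label{classical}
 (L_{\cC\cC})^{-1}_{xy}\le2^{-\sqrt\lambda/2}\qquad(|x-y|\ge\rho/2).
\end{equation}

Fix $a\in\cC$ and let $\cC_j=\{b\in\cC:|b-a|\le j\rho\}$. Close the
layers $\cC_1$, $\cC_2\setminus\cC_1,\dots$ in turn, each in random
order. Let $X^j$ be the resolvent for $\cC_j$, and let $\psi^j$ be row
$a$ of $X^jS$, restricted to $\cC\setminus\cC_j$. When a port $b$ is
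closed, this row changes by $\psi_y\mapsto\psi_y+\zeta\psi_bS^t_{by}$.

For $x\in\cC$ let $\phi_x$ be $1/8$ plus the probability that the chain
started at $x$ reaches $\cC\setminus\cC_{j+1}$ before it leaves $\cC$.
Put $\phi=0$ elsewhere. Then $\phi\ge1$ on $\cC\setminus\cC_{j+1}$, and
$L\phi\ge q/32$ on $\cC_{j+1}$. By \eqref{classical}, $\phi\le1/4$
within distance $(j+\frac12)\rho$ of $a$. Closing $b$ adds
\[
 T^t_{xb}\,(L^t\phi)_b/(1-T^t_{bb})-(\Xi_b\phi)_x
\]
to $(L^t\phi)_x$. Apply Lemma \ref{mart} with $\cQ=\cC$ to the two
subsets $\cC_j$ and $\cC_{j+1}\setminus\cC_j$. By \eqref{m2} and
induction on $t$, it is likely that $L^t\phi\ge0$ on the open ports of
$\cC_{j+1}$ at all times.

As long as this holds, $\sum_y|\psi_y|^2\phi_y$ is a supermartingale
while layer $j+1$ is closed. Indeed its mean increment is
$-|\psi_b|^2(L^t\phi)_b/(1-T^t_{bb})$. If $\|X^j\|\le\e^\lambda$, then
$\psi^j$ is negligible beyond distance $(j+\frac12)\rho$ by \eqref{R4}.
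Let $\Phi_j$ equal $\|\psi^j\|_2^2$ if none of these likely events has
failed so far, and $0$ otherwise. We have shown that
\[
 \E\Phi_{j+1}\le\tfrac14\E\Phi_j+\text{negligible},\qquad
 \Phi_1\le\e^{2\lambda}.
\]
So it is likely that $\psi^j$ is negligible for
$j=\lceil\lambda^2\rceil$. Finally, block inversion gives
$X_{ab}=\sum_{y\notin\cC_j}\psi^j_yX_{yb}$ for $b\notin\cC_j$.
\end{proof}

The next lemma passes from local resolvents to the global one.

\begin{lem}\label{patch}
Let $H$ be a matrix on a set $\cJ$ of ports with $v_a\le\lambda$, such
that $|H_{ab}|\le\e^{C\lambda-|a-b|/l}$. Let
$\lambda^2\le\lambda^2l\le\rho\le\delta^{-20}$. Suppose that for each $a$
there is a set $\cJ(a)$ of at most $N$ ports, containing all ports of
$\cJ$ within $2\rho$ of $a$, with the following property. Row $a$ of
$(1-H_{\cJ(a)\cJ(a)})^{-1}$ is bounded by $\e^{C\lambda}$ and is
negligible beyond distance $\rho$. Then $1-H$ is invertible and
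\[
 |(1-H)^{-1}_{ab}|\le\e^{C'\lambda-|a-b|/\rho}.
\]
Row $a$ of $(1-H)^{-1}$ differs negligibly from the local row.
\end{lem}

\begin{proof}
Let row $a$ of $P$ be the local row cut off at distance $\rho$, and
write $P(1-H)=1-E$. If $|a-b|\le2\rho$, then $E_{ab}$ comes from the
part cut off and is negligible. Otherwise
$|E_{ab}|\le\e^{C\lambda-|a-b|/2l}$. Hence
$\sup_a\sum_b|E_{ab}|\e^{|a-b|/\rho}$ is negligible, and
$(1-H)^{-1}=\sum_jE^jP$.
\end{proof}

\section{Thinning the ports}\label{s:dec}

This is the first half of step $k$. We start from a regular state and
choose the set $\cR$ of ports to be kept open. Give each port an
independent \emph{mark} with probability $q$. For $a\ne b$ put
\[
 w_{ab}=\delta^{-2}(T_{ab}^2+T_{ba}^2)+\delta^{-12}\gamma(a-b)^4 .
\]
Then $\sum_bw_{ab}\le2$ by \eqref{R2}. Say that $a$ and $b$
\emph{conflict} if $w_{ab}>\sqrt q$. A port has at most $2q^{-1/2}$
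conflicts. Let $\cR$ consist of the marked ports of $\cA$ which conflict
with no other marked port of $\cA$, and put $\cC=\cA\setminus\cR$.

We require \eqref{thin} for all $a\in\cA$, the bounds \eqref{gap}, and
\begin{equation}\label{samp}
 \sum_{b\in\cR\setminus a}w_{ab}\le\lambda\sqrt q\quad(a\in\cR),\qquad
 \sum_{b\in\cR,\,|b-x|\le\ell_{k+1}}\gamma(x-b)\le\delta_{k+1}^{-1/100}
 \quad(x\in\Z^d).
\end{equation}
Each of these conditions is likely. The first sum in \eqref{samp} is
dominated by a sum of independent terms of size at most $\sqrt q$, with
mean at most $2q$. The second is dominated by a sum of independent terms
of size at most $1$, with mean at most $C\lambda^{24}\delta^{-1/100}$ by
\eqref{dens}. Chernoff's bound applies to both.

For \eqref{thin} and \eqref{gap}, note that a port belongs to $\cR$ with
probability between $q(1-2\sqrt q)$ and $q$. These events have a
dependency graph of degree at most $C/q$. By Hoeffding's inequality for
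dependency graphs \cite{janson} and \eqref{R2}, the sum
$\sum_{b\in\cR\setminus a}T_{ab}$ deviates from its mean by $q/4$ with
probability at most $2\exp(-cq^3/\delta^2)$. Columns are alike. Since
$T_{aa}\le4\varepsilon$, both conditions follow.

Ports at distance more than $\delta^{-20}$ contribute at most
$\delta^8$ to any of these sums and cause no conflicts. So Lemma
\ref{seq}, with cubes of side $\lceil\delta^{-20}\rceil$, supplies marks
for which all the conditions hold. Marks are not true variables, and a
failure of one of these trials creates no defect. The argument is
unchanged if one prescribed port is marked with probability one.

\begin{lem}\label{dec}
The ports of $\cC$ can be closed, with one trial for each cube of side
$b=\lceil\lambda^2\ell'\rceil$, so that the new state has the following
properties. The matrix $L$ is $(\varepsilon_k+\delta^{1/4})$-close to
$\cL$, and with $\bar\delta=q^{1/10}\delta$,
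\begin{gather}
 \sum\nolimits_{y\in\cR\setminus x}(T_{xy}^2+T_{yx}^2)\le\bar\delta^2
 \qquad(x\in\cR),\label{flat}\\
 |G_{xy}|\le\exp\big(C\lambda+v_x+v_y-|x-y|/\ell'\big).\label{tail}
\end{gather}
\end{lem}

\begin{proof}
Order $\cC$ by independent uniform labels. For each cube $B$ consider
the local process which closes only $\cC\cap7B$, in this order. We
require the conclusions of Lemma \ref{mart} with $\cQ=\cA\cap7B$. We
also require those of Lemma \ref{range} for every initial segment of the
order. By Lemma \ref{seq} we obtain labels and phases for which this
holds in all cubes. A failure creates a defect with support $B$,
centered at its first site.

Now close all of $\cC$ in the order of the labels. At any time, Lemma
\ref{patch} applies to $H=WS$ on the ports closed so far, with $l=\ell$
and $\rho=\ell'$. By \eqref{res} and \eqref{R4}, the bound \eqref{tail}
holds at all times. By the last assertion of Lemma \ref{patch}, the
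entries $S^t_{xy}$ with $x,y\in5B$ differ negligibly from those of the
local process.

Let $\Theta_B$ be the sum of the global $\Xi_a$ over $a\in\cC\cap B$.
Since $\cL\le1$, \eqref{m1} bounds its norm on $5B$ by $2\delta^{1/3}$.
By \eqref{bil} we have $|\Xi_a(x,y)|\le C|S^t_{xa}||S^t_{ay}|$, also when
$x$ or $y$ is $\partial$. So \eqref{tail} gives the decay needed in
Lemma \ref{sum}. That lemma, \eqref{schur} and Lemma \ref{close} prove
the claim on $L$. By \eqref{samp} and the last part of Lemma \ref{mart},
the sum in \eqref{flat} is at most
$(\lambda\sqrt q+2\lambda^3q^{1/4})\delta^2$ plus a negligible amount.
\end{proof}

\section{Removing the defects}\label{s:heal}

This is the second half of step $k$. Here $S$ and $G$ refer to the state
given by Lemma \ref{dec}. Link two defects if their supports are within
distance $\lambda^4\ell'$, and call the connected components
\emph{clusters}. A cluster is \emph{small} if its total weight is at most
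$\lambda$. Its diameter is then at most $2\lambda^5\ell'$. We try to
restore the true variables in every small cluster.

\subsection{One cluster}

Let $\cF$ be the set of ports on which the variables of a small cluster
act. It contains all $K(x)$ ports of any site of the cluster with a
suspended rotation. We have $|\cF|\le\lambda$, and $v_a\le\lambda$ on
$\cF$. Put $\sigma=\lambda^3\bar\delta^{2/3}$.

\begin{lem}\label{heal}
There is a procedure which inserts the true variables of the cluster
and closes a set $D$ of open ports with their true phases. It looks at
no other variables, and $D$ lies within $\lambda^3\ell'$ of the cluster.
With probability at least $1-\delta^p$, the resulting matrices
$\widehat G,\widehat S$ have the following properties. The entries of
$\widehat G$ on $\cF\cup D$ are at most $\e^{C\lambda}$. For the
remaining open ports $x,y$,
\begin{equation}\label{small}
 \|(\widehat S-S)_{x\cdot}\|_2,\ \|(\widehat S-S)_{\cdot y}\|_2
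 \le u\sqrt\sigma,\qquad |(\widehat S-S)_{xy}|\le u\sigma,
\end{equation}
with $u=C\lambda^5$. Moreover
$\|S_{xD}\|_2^2,\|S_{Dy}\|_2^2\le\sigma$.
\end{lem}

\begin{proof}
We shall always have $|D|\le\lambda^2/\sigma$. By \eqref{flat},
$\|S_{xD}\|_2^2\le|D|^{1/2}\bar\delta\le\sigma$ for $x\notin D$, and
likewise for columns. The off-diagonal part of $S_{DD}$ has squared
Hilbert--Schmidt norm at most $|D|^{3/2}\bar\delta\le\lambda^{-3/2}$.
Hence $\|S_{DD}\|\le1/2$. Let $S^D$ be obtained from $S$ by closing $D$
with any phases. Then $S^D-S$ satisfies \eqref{small} with $u=2$.

Start with $D$ equal to the set of open ports in $\cF$. Let
$\widehat S^D$ be obtained by closing all of $\cF$ with the true
variables. Under their original law, the unitary matrix which closes
$\cF$ is invariant under multiplication by phases. Their actual law has
density at most $\e^\lambda$. Apply Lemma \ref{wegner} to the state with
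$\cF$ reopened. It shows that
$\|\widehat G_{\cF\cF}\|\le\e^{3\lambda}$, except with probability
$\e^{-\lambda}$.

We now perform rounds. The matrix $E=\widehat S^D-S^D$ has norm at most
$2$. Its rank is at most $\lambda$, because the two closures differ only
on $\cF$. Let $\Pi,\Pi'$ project on the ranges of $E$ and $E^*$. Let $D'$
consist of the open ports $a$ within $\lambda^2\ell'$ of $\cF\cup D$ for
which $\Pi_{aa}+\Pi'_{aa}>\sigma$. Then $|D'|\le2\lambda/\sigma$. Close
$D'$ in both systems with its fresh phases $W$, and put
\[
 X=(W^{-1}-S^D_{D'D'})^{-1},\qquad
 \widehat X=(W^{-1}-\widehat S^D_{D'D'})^{-1}.
\]
Replace $D$ by $D\cup D'$. Stop if $\|\widehat X\|\le\lambda^5$, give up
if $\|\widehat X\|>\e^\lambda$, and otherwise begin another round. Give
up also after $\lceil2p/\eta\rceil$ rounds.

The number of rounds is bounded. So, until we give up, \eqref{res} shows
that the entries of $\widehat G$ between ports with $v\le\lambda$ are at
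most $\e^{C\lambda}$. By \eqref{res} and \eqref{tail}, the rows and
columns of $E$ at distance more than $\lambda^2\ell'$ from $\cF\cup D$
are therefore negligible. Since $E=\Pi E\Pi'$, the choice of $D'$ shows
that $E$ satisfies \eqref{small} with $u=2$ outside $D'$. In particular
$\|\widehat S^D_{xD'}\|_2$ and $\|\widehat S^D_{D'y}\|_2$ are at most
$5\sqrt\sigma$. Closing $D'$ adds
$\widehat S^D_{\cdot D'}\widehat X\widehat S^D_{D'\cdot}$. So
\eqref{small} holds when we stop.

It remains to bound the probability of giving up. We have $\|X\|\le2$,
since $X$ is a block of the resolvent of $S$ on $D\cup D'$. With $E$
restricted to $D'$,
\[
 \widehat X=X+XEX+XE\widehat XEX .
\]
The last term involves only $\lambda^2$ matrix elements of $\widehat X$,
between vectors which do not depend on $W$. By Lemma \ref{wegner} they
are all at most $\lambda^3$, except with conditional probability
$C/\lambda$. In that case $\|\widehat X\|\le C\lambda^4$ and we stop. The
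same lemma bounds the probability that $\|\widehat X\|>\e^\lambda$ by
$CN^3\e^{-\lambda}$. The total is less than $\delta^p$.
\end{proof}

\subsection{All small clusters}

For each small cluster we make a trial, in which values are acceptable
if the procedure succeeds. Its variables are those of the cluster and
the fresh phases within $\lambda^3\ell'$ of it. These neighborhoods are
disjoint and meet no other defect. On success we reveal only the
variables used. The other phases stay fresh, because success does not
depend on them, and the defects of the cluster disappear. On failure the
state is left unchanged, and all variables of the trial form one new
defect of weight $N$. Its support is the neighborhood. Its center, to
which the coin is attached, is the first center of the cluster.

Carry out the successful operations one after another. Each changes $W$
by a matrix $\Delta$ supported on its set $I=\cF\cup D$. These sets have
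diameter at most $\ell_{k+1}=\lambda^6\ell'$ and mutual distance at least
$\lambda^4\ell'/2$. On each of them
$(1-\Delta G)^{-1}=1+\Delta\widehat G$ is at most $\e^{C\lambda}$, and by
\eqref{tail} the coupling between them is negligible. So Lemma
\ref{patch} applies to $H=\Delta G$, for any number of the operations,
with $l=\ell'$ and $\rho=\ell_{k+1}$. It gives \eqref{tail} with
$\ell_{k+1}$ in place of $\ell'$. Since $C\lambda_k\le\lambda_{k+1}$, this
is \eqref{R4} at level $k+1$.

By \eqref{res} and \eqref{tail}, earlier operations change the rows and
columns of $G$ in $I$ only negligibly. So each operation changes $S$ as
it would alone, up to a negligible error. A given row or column feels at
most one operation appreciably. By \eqref{small}, the fourth powers of
the changes in a row add up to at most
$C\lambda^{20}\sigma^3=C\lambda^{29}\bar\delta^2$. With \eqref{flat} and
\eqref{samp} this proves \eqref{R2} and \eqref{R3} at level $k+1$.

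For each operation, subtract the new matrix $1-T$ from the Schur
complement of the old one with $D$ eliminated. The difference has zero
row and column sums, and it plays the role of $\Xi_a$ in \eqref{schur}.
By Lemma \ref{heal} its absolute row and column sums on the ports are at
most $C\lambda^5\sqrt\sigma$. Its $(x,y)$ entry is at most
\[
 \exp\big(C\lambda-(\dist(x,I)+\dist(y,I))/\ell_{k+1}\big).
\]
For the entry $(\partial,\partial)$ this follows from the zero sums.
Group the operations by cubes of side $\lceil\lambda^2\ell_{k+1}\rceil$.
Each cube has at most $C\lambda^{4d}$ of them. Lemmas \ref{sum} and
\ref{close} now show that the new $L$ is $\varepsilon_{k+1}$-close to
$\cL$. This completes step $k$.

\subsection{Defects are rare}

The supports, centers and weights of all defects are functions of the
coins alone, and the coins are independent.

\begin{lem}\label{count}
Let $\pi_k$ be the largest probability that a given site is the center
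of a defect after step $k$. For every $p'$ one can choose $p$ so that
$\pi_k\le\delta_k^{p'}$ for all $k$.
\end{lem}

\begin{proof}
Whether a cluster is small can be decided within distance
$\delta_k^{-18}$ of any of its centers. By induction, the event in
question depends only on the coins within distance $N_k$.

Let $j$ be the largest level with $N_j^{4d}\le\lambda_k$. Then $j<k$ and
$\delta_j\le\delta_k^\vartheta$, where $\vartheta=\eta/(240d^2)$. If there
is no such level, then $\delta_0\le\delta_k^\vartheta$, and we simply use
$\pi_k\le C\delta_0^p$.

Suppose that a defect centered at $x$ is present after step $k$.
Consider the coins within $\delta_k^{-18}$ of $x$ which belong to steps
$j+1,\dots,k$, or to rotations with $3K>N_j$. One of them fails with
probability at most $CN_k\delta_j^p$. If none fails, the cluster of our
defect was not small in step $k$. So defects of total weight more than
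$\lambda_k$ are centered within $\delta_k^{-18}$ of $x$. All of them have
weight at most $N_j$ and were present after step $j$. One center carries
total weight at most $3N_j^2$. Hence, for any fixed $m$, there are $m$
such centers at mutual distance more than $2N_j$. By independence,
\[
 \pi_k\le CN_k\delta_j^p+(N_k\pi_j)^m .
\]
We may assume $\vartheta p'\ge60d$. Take $m=\lceil4/\vartheta\rceil$ and
$p\ge(p'+30d+1)/\vartheta$. The claim follows by induction.
\end{proof}

We fix $p'=200d^2$ and the corresponding $p$. Call a site
\emph{disturbed} in step $k$ if it lies within $3\delta_k^{-20}$ of a
defect present during that step, or of a cube whose trial for the marks
fails. By Lemma \ref{count} this has probability at most
$\delta_k^{40}$.

\section{Changing the regularization}\label{s:reg}

So far the symmetry has been broken by ideal leads. We now return to the
field $h$ of \eqref{action}.

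\begin{proof}[Proof of Theorem \ref{thm1}]
Let $o$ be one of the last $n$ ports at $x$, and mark it in every step.
It can be closed in step $k$ only if $x$ is disturbed or a port in
conflict with $o$ is marked. The probability that this ever happens is
at most
\[
 \sum\nolimits_k\big(\delta_k^{40}+2\sqrt{q_k}\big)\le\varepsilon .
\]
For large $k$ the second bound in \eqref{R2} leaves room for only one
open port in $\Lambda$. By Lemma \ref{count}, the probability that any
defect remains tends to zero as $k\to\infty$. If $\cA=\{o\}$ and there is
no defect, the state is the true network with the single ideal lead $o$.
Regularity then gives $1-T_{oo}\ge(1-\varepsilon)/(1+\Gamma_{oo})$. Hence
\begin{equation}\label{refl}
 \limsup\nolimits_{M\to\infty}\E\,T_{oo}\le3\varepsilon .
\end{equation}

Now add any further leads. Closing one of them with a uniform phase
restores the law of the network without it, and it leaves the
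conditional mean of $S_{oo}$ unchanged. By Jensen's inequality, adding
leads can only decrease $\E T_{oo}$. So \eqref{refl} holds uniformly in
the additional leads, and in particular for every $h\ge0$. The theorem
follows from \eqref{cf1}, since
\[
 0\le\big(1+(1-T_{oo})\sinh^2t\big)^{-1}-\cosh^{-2}t\le T_{oo}.
 \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We first exchange the field leads for ideal ones. Take a network with an
ideal lead $a$, and put a barrier of transmission $t$ on it. By Haar
invariance we may give the reflection at the barrier a uniform phase.
Put $\kappa=1-T_{aa}$ and $\varkappa=t+\kappa-t\kappa$. Average over the
phase as in \eqref{step}. For $x,y\ne a$ the transmission probabilities
$T_{xy}$, $T_{xa}$, $T_{ay}$ become
\[
 T_{xy}+(1-t)T_{xa}T_{ay}/\varkappa,\qquad tT_{xa}/\varkappa,\qquad
 tT_{ay}/\varkappa .
\]
Let $m_-$ and $m_+$ be the averages of $f$ with weights $T_{xa}/\kappa$
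and $T_{ay}/\kappa$. A short calculation shows that the averaged energy is
\[
 \cE(t)=\cE(0)+\frac{t\kappa}\varkappa\,
 \re\big[\overline{(f_a-m_-)}(f_a-m_+)\big].
\]
Since $\kappa\le\varkappa\le1$, it follows that
\begin{equation}\label{interp}
 |\cE(t)-t\,\cE(1)-(1-t)\,\cE(0)|\le4t\,T_{aa},\qquad
 |\cE(1)-\cE(0)|\le4 .
\end{equation}
Replace the field leads, one at a time, by ideal leads which are present
with probability $h/M$. By \eqref{refl} and \eqref{interp} this changes
$\E\cE$ by $O(\varepsilon h|\Lambda|)$. The binomial laws with parameters
$(M,h/M)$ and $(n,h/n)$ can be coupled through a Poisson variable, with
mean difference at most $h^2/M+h^2/n$. So, with the same error, we may
use the network with ideal leads $\cX$, where $\cX$ contains each of the
last $n$ ports of each site independently with probability $h/n$.

Choose $k$ and $\theta$ so that $q_0\cdots q_{k-1}=h/n$. This is
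possible because the product equals $(\delta_k/\delta_0)^{30}$, and its
ranges for consecutive $k\ge1$ overlap as $\theta$ varies. Let $\cX_j$
consist of the ports which are open at level $j$ and are marked in all
steps $j,\dots,k-1$. Here we mean the original independent marks, not
their substitutes. Then we can take $\cX=\cX_0$, and $\cX_k$ is the set
$\cA$ of level $k$.

The expected number of open ports at level $j$ is at most
$2n|\Lambda|q_0\cdots q_{j-1}$. A port lies in
$\cX_j\triangle\cX_{j+1}$ only because of a conflict or a disturbance in
step $j$, and the later marks are independent of both. Since
$q_0\cdots q_j\ge\delta_j^{31}$, we obtain
\[
 \E|\cX\triangle\cA|\le Ch|\Lambda|\sum\nolimits_j\sqrt{q_j}
 \le\varepsilon h|\Lambda| .
\]
The expected weight of the defects with a given center at level $k$ is
at most
\[
 3N_{k-1}^2\pi_{k-1}+\sum\nolimits_{3K>N_{k-1}}3K^{1-p}
 \le\delta_k^{40}\le\varepsilon h .
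\]

Let $r$ be $|\cX\triangle\cA|$ plus the total weight of the defects.
Extend by zero the scattering matrices of the state and of the true
network with leads $\cX$. By \eqref{res} they differ by a matrix of rank
$O(r)$. Since $\cE=\|f\|_2^2-\re\Tr(\bar fSfS^*)$, their energies differ
by $O(r)$. The energy of the state is $(1+O(\varepsilon))\|f\|_\cL^2$.
The minimizer in \eqref{ref} has $|u|\le1$, so $\|f\|_\cL^2$ changes by at
most $4$ when a port is added. Thus, as $M\to\infty$ and then
$|\Lambda|\to\infty$,
\begin{equation}\label{red}
 \E\,\cE=\E\,(f,(1+\Gamma_\cX)^{-1}f)+O(\varepsilon h|\Lambda|)
 +o(|\Lambda|),
\end{equation}
where $\Gamma_\cX$ is the matrix $\Gamma$ on $\cX$.

Put $z=\beta\omega/(h+\beta\omega)$. The choice $u=(1-z)f$ on $\Lambda$ in
\eqref{ref} bounds the expectation on the right of \eqref{red} by
$hz|\Lambda|+o(|\Lambda|)$. For the lower bound we may assume $\omega>0$.
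We use
\[
 (f,(1+\Gamma_\cX)^{-1}f)\ge2z|\cX|-z^2(f,(1+\Gamma_\cX)f).
\]
For $u$ supported in $\Lambda$ we have
$(f,u)=\omega^{-1}(\nabla f,\nabla u)$, where $f$ now denotes the plane
wave on $\Z^d$. By duality,
\[
 \E(f,\Gamma_\cX f)\le\big(Ch/\beta+h^2/(\beta\omega)+o(1)\big)|\Lambda|.
\]
This gives the lower bound $h(z-C/\beta)|\Lambda|-o(|\Lambda|)$. With
\eqref{cf2} we conclude that
$1-h\widehat\cG_\Lambda(\xi)=z+O(\varepsilon)+o(1)$.
\end{proof}

\section{Appendix: The limit of many channels}

We reduce the number of ports per site from $M^2$ to $n$, with bounds
uniform in $M$, and obtain a regular state at level $0$.

Two facts on a Haar unitary $O\in\mathrm U(m)$ are used. A function which
is $1$-Lipschitz in the Hilbert--Schmidt norm deviates from its mean by
more than $u/\sqrt m$ with probability at most $2\e^{-cu^2}$
\cite[Ch.~5]{meckes}. Also
\begin{equation}\label{chevet}
 \E\|YOY'\|\le Cm^{-1/2}\big(\|Y\|\|Y'\|_\HS+\|Y\|_\HS\|Y'\|\big).
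\end{equation}
For a Gaussian matrix $g$ with entries of variance $1/m$ this is
Chevet's inequality. It carries over by Jensen's inequality, since in
$g=O|g|$ the factors are independent and $\E|g|$ is a multiple of the
identity bounded away from zero.

Place the boundary leads at the outer ends of their edges, and let
$S_{xy}$ denote the block of $S$ between two sites. A \emph{round} treats
the sites of $\Lambda$ in turn and reduces the number of ports of each
from $K$ to $K-m$, where $s=K^{-\alpha}$ and $m=\lfloor sK\rfloor$. Note
that $\beta\le s^4K$. Put
\begin{gather*}
 \tn Y=\max\big(\|Y\|/s,\ \|Y\|_\HS/\sqrt\beta\big),\qquad
 k_{xy}=|x-y|^{-d-1}\e^{-(1-s)|x-y|},\\
 c_{xy}=\|S_{xy}\|_\HS^2,\qquad
 \mathcal B(u,v)=\sum\nolimits_{x\ne y}u_xc_{xy}(v_x-v_y).
\end{gather*}
We have $\sum_{z\ne x,y}k_{xz}k_{zy}\le Ck_{xy}$. We claim that at the
start of every round
\begin{equation}\label{A}
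\begin{gathered}
 \tn{S_{xy}}\le Hk_{xy}\qquad(x\ne y),\\
 |\mathcal B(u,v)-\beta(\nabla u,\nabla v)|\le
 \varepsilon'\beta\|\nabla u\|\|\nabla v\|
\end{gathered}
\end{equation}
for $u,v$ supported in $\Lambda$. Initially $H=10$ and
$\varepsilon'=o(1)$, and a round increases $H$ and $\varepsilon'$ by at
most $Cs^{3/2}$. The sum of $s^{3/2}$ over all rounds is
$O(n^{-\alpha/2})$. So $H\le20$ and $\varepsilon'\le Cn^{-\alpha/2}$
throughout.

For $K=M^2$, the block of $U_x$ between its $2dM$ edge channels has norm
$O(M^{-1/2})$ with probability tending to one, by the two facts above.
Expand \eqref{smat} in this block, with $\Lambda$ and $\beta$ fixed. If
$xy$ is an edge which meets $\Lambda$, then $S_{xy}$ is $\sqrt\tau$ times
a partial isometry of rank $M$, plus an error. The error, and every other
off-diagonal block, has norm $O(M^{-1})$ and rank $O(M)$. This gives
\eqref{A}.

\subsection{One round}

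Consider the operation at $z$, and write $S_0=S_{zz}$. The closed
outgoing and incoming directions are given by independent Haar
isometries $P,P':\mathbb C^m\to\mathbb C^K$. Put
$X=P'(1-P^*S_0P')^{-1}P^*$. Up to a change of basis, for $x,y\ne z$,
\[
 S_{zy}\mapsto VS_{zy},\quad V=(1-PP^*)(1+S_0X),\qquad
 S_{xy}\mapsto S_{xy}+S_{xz}XS_{zy}.
\]
The blocks $S_{xz}$ change symmetrically.

We accept the rotations if $\|P^*S_0P'\|\le C\sqrt s$ and, for every
$Y=S_{zy}/\tn{S_{zy}}$ with $0<|y-z|\le K$,
\begin{gather*}
 \tn{P^*Y}\le C\sqrt s,\qquad \tn{Y^*S_0P'}\le C\sqrt s,\\
 \|Y^*S_0P'P^*Y\|\le Cs^{7/2},\qquad
 |\Tr Y^*S_0P'P^*Y|\le Cs^{3/2}\beta ,
\end{gather*}
and if the symmetric conditions hold for the blocks $S_{yz}$. Each bound
fails with probability at most $C\e^{-cs^2K}$. For the first three this
follows directly from \eqref{chevet} and concentration. For the last
two, replace $P'$ by $P'O$ with $O$ Haar in $\mathrm U(m)$, and apply
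the same facts to $O$; the trace has mean zero. So the acceptable set has
measure at least $1-K^{-p}$, as a trial requires.

Accepted rotations give $\|X\|\le2$ and $\|V\|\le3$. During a round each
block is multiplied at most twice. The terms added to it sum to
$O(sk_{xy})$ in the norm $\tn\cdot$. By induction over the sites,
$\tn{S_{xy}}\le100Hk_{xy}$ throughout the round. Unitarity then gives
$0\le1-S_0^*S_0\le Cs^2$.

With $w=(1-P^*S_0P')^{-1}P^*Y$ we have $P^*(Y+S_0P'w)=w$. Therefore
\[
 (VY)^*VY-Y^*Y=Y^*S_0P'w+w^*P'^*S_0^*Y-w^*P'^*(1-S_0^*S_0)P'w .
\]
The right side has norm $O(s^{7/2})$ and trace $O(s^{3/2}\beta)$. So for
$|y-z|\le K$ the multiplication increases $\tn{S_{zy}}$ by at most a
factor $1+Cs^{3/2}$. It changes $c_{zy}$ by $O(s^{3/2}\beta k_{zy}^2)$.
If $x$ and $y$ are both within $K$ of $z$, then
$\tn{S_{xz}XS_{zy}}\le Cs^2k_{xz}k_{zy}$.

This proves the first line of \eqref{A} for the next round when
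$|x-y|\le K/2$, since the remaining $z$ contribute
$O(\e^{-cK}k_{xy})$. When $|x-y|>K/2$ the crude bound $100Hk_{xy}$
suffices. Indeed, $s$ grows by at least $\alpha s^2/2$, which multiplies
$k_{xy}$ by at least $\e^{\alpha s^2K/4}$.

The same estimates show that the operation at $z$ changes each $c_{xy}$
by at most $Cs^{3/2}\beta\,\e^{-(|x-z|+|y-z|)/2}$. By unitarity
$\mathcal B(1,v)=0$ before and after, so we may replace $u_x$ by
$u_x-u_z$. Write the differences of $u$ and $v$ as sums along paths, and
sum over $z$. The round changes $\mathcal B(u,v)$ by at most
$Cs^{3/2}\beta\|\nabla u\|\|\nabla v\|$. This proves \eqref{A}.

\subsection{The last rotations}

Now $K=n$. Treat the sites in turn. Accept the rotations at $z$ if two
conditions hold. First, $T_{ab},T_{ba}\le n^{-0.99}$ for all $a$ at $z$
and all $b$ at $z$ or at an earlier site within distance $n$. Second, the
block $T_{zz}$ is within $Cs$ in norm of the matrix $J$ with all entries
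$1/n$.

The first condition fails with probability at most $\e^{-n^c}$, by
concentration. For the second, $S_{zz}$ is within $Cs^2$ of a Haar
unitary $O$. Since the operator norm is submultiplicative for entrywise
products, we may replace $T_{zz}$ by $T_0=(|O_{ab}|^2)$. Given one row of
$O$, another row is uniform on the unit sphere orthogonal to it. By
concentration, the off-diagonal entries of $T_0T_0^*-J$ are
$O(n^{-1.48})$ and its diagonal entries are $O(n^{-0.99})$, except with
probability $\e^{-n^c}$. Hence
$\|T_0-J\|^2=\|T_0T_0^*-J\|\le Cn^{-0.48}$, as needed.

The bounds \eqref{R2} and \eqref{R3} at level $0$ follow from the first
condition, from \eqref{A}, and from $\beta\le n\le2\beta^{1.001}$.

To compare $L$ with $\cL$, write $f=\bar f+f^\perp$, where $\bar f$ is
the mean over the ports of each site. We have
\[
 (\bar f,L\bar g)=\mathcal B(\bar f,\bar g),\qquad
 (f^\perp,Lg^\perp)=(f^\perp,g^\perp)+O(s)\|f^\perp\|_2\|g^\perp\|_2 .
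\]
The vector of row sums of a block $T_{xy}$ has squared norm at most
$\|S_{xy}\|^2c_{xy}$, and so does the vector of column sums. Hence
\[
 |(f^\perp,L\bar g)|,\ |(\bar g,Lf^\perp)|\le
 Cs\sqrt\beta\,\|f^\perp\|_2\|\nabla\bar g\| .
\]
On the other hand, $\cL$ is the identity on the vectors $f^\perp$. On
functions of the sites its form is that of
$-\beta\Delta(1-\beta\Delta/n)^{-1}$. So $L$ is
$C(\varepsilon'+s+\beta/n)$-close to $\cL$, and this number is less than
$\varepsilon_0$.

It remains to check \eqref{R4}. For open ports it follows from
\eqref{A}. For a closed port $a$ at $x$, let $G_{a,y}$ be the part of row
$a$ on the open ports or leads at $y$, and put
$\rho_a=\sum_y\e^{|y-x|/2}\|G_{a,y}\|_2$. When $a$ is closed we have
$\rho_a\le C$. By \eqref{res}, the operation at $z$ at most triples the
term $y=z$, and it adds at most $Cs$ times that term to the others. So a
round multiplies $\rho_a$ by at most $4$. At most $K(x)$ rounds remain,
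and hence $\rho_a\le C4^{K(x)}$. Columns are alike. Finally, the
operation at $z$ changes an entry between two closed ports $a,b$ by at
most $2\|G_{a,z}\|_2\|G_{z,b}\|_2$. Sum over $z$ and over the rounds, and
use $K4^K\le\e^{3K}$. This gives \eqref{R4} with $\ell_0=2$, and
completes the proof of Theorem \ref{ind}.

\end{document}
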